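\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\normal}{\trianglelefteq}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\supp}{supp}

\title{\bfseries Balls in groups: effective structure from small doubling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tessera and Tointon described the fine-scale structure of a group containing a ball of polynomial volume, provided that the radius exceeds an ineffective threshold. We make their theorem effective. We also obtain the same structure from a single doubling condition $|S^{2n}|\le K|S^n|$, with an explicit threshold on $n$ and with the optimal bound $\lfloor\log_2K\rfloor$ on the dimension. The main ingredient is an effective form of the Breuillard--Green--Tao theorem: a finite $K$-approximate subgroup of an arbitrary group is covered by $\exp(K^{O(1)})$ cosets of a finite-by-nilpotent subgroup. The proof uses neither ultrafilters nor the solution to Hilbert's fifth problem. It also shows that a group is virtually nilpotent if $|S^n|\le n^{c\log\log n}|S|$ for one large $n$, improving a result of Shalom and Tao.
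\end{abstract}

\tableofcontents

\section{Introduction}

One ball of moderate size in a Cayley graph determines much of the algebraic structure of the group. The most precise result of this kind is due to Tessera and Tointon \cite{tt}. They show that if a ball has polynomial volume, then at every larger scale the group is modelled, up to a finite normal subgroup, on a lattice in a virtually nilpotent Lie group of sharply bounded dimension. Their theorem applies once the radius exceeds a threshold for which the proof gives no bound. This is inherited from the structure theorem for approximate groups of Breuillard, Green and Tao \cite{bgt}, which is proved using ultrafilters.

In this paper we give a short finitary proof of that structure theorem, with explicit bounds. We use it to improve the main result of \cite{tt} in two ways. First, the ineffective threshold disappears. Second, the polynomial-volume hypothesis can be replaced by a doubling hypothesis at one scale, with bounds on the dimension and index that are still optimal.

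Throughout, a subset of a group is called \emph{symmetric} if it is closed under inverses and contains the identity, and $S$ denotes a finite symmetric generating set of a group $G$. All implied constants are effectively computable.

\subsection{A brief history of bounds for approximate groups and balls}

Gromov \cite{gromov} proved that groups of polynomial growth are virtually nilpotent. Shalom and Tao \cite{st} showed that it is enough to have $|S^n|\le n^{c(\log\log n)^c}$ for one large $n$, where $c>0$ is a small absolute constant. Results that are uniform in $|S|$ come from the theory of approximate groups. A \emph{$K$-approximate group} is a finite symmetric set $A$ such that $A^2$ is covered by at most $K$ left translates of $A$. The central result, which builds on work of Hrushovski \cite{hrushovski}, is as follows.

\begin{theorem}[Breuillard--Green--Tao {\cite[Theorem 1.6]{bgt}}]\label{thm:bgt}
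For every $K\ge1$ there exists $k^*(K)$ with the following property. If $A$ is a $K$-approximate group then there are subgroups $H\normal\Gamma\le\la A\ra$ such that $A^4$ contains $H$ and a generating set for $\Gamma$, the quotient $\Gamma/H$ is nilpotent of rank and class at most $k^*(K)$, and $A$ is covered by at most $k^*(K)$ left cosets of $\Gamma$.
\end{theorem}

The rank and class can be reduced to $O(K^2\log K)$ if $A^4$ is replaced by $A^{12}$, and to $6\log_2K$ if it is replaced by an ineffective power of $A$ \cite[Remark 1.9]{bgt}. To our knowledge, no effective bound on the number of cosets has been obtained for general groups. Such bounds are known in various special classes. The closest to ours is due to Tointon \cite{resid}, who obtained $\exp(K^{O(1)})$ cosets and class at most $K^6$ in residually nilpotent groups, with $H\subseteq A^{O_K(1)}$. A polynomial bound on the number of cosets is impossible \cite[Fact 4.18]{bt}.

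Write $g(d)$ for the largest order of a finite subgroup of $\mathrm{GL}_d(\Z)$. A group is \emph{$d$-nilpotent} if it has generators $u_1,\ldots,u_d$ with $[u_i,u_j]\in\la u_{j+1},\ldots,u_d\ra$ for all $i<j$. Starting from Theorem \ref{thm:bgt}, Tessera and Tointon proved a multi-scale theorem \cite[Corollary 2.6]{tt}, whose simplest consequence is the following.

\begin{theorem}[Tessera--Tointon {\cite[Corollary 1.11]{tt}}]\label{thm:tt.simple}
For each integer $d\ge0$ there are $\eps>0$ and an ineffective $n_0^*$ such that the following holds. If $|S^n|\le\eps n^{d+1}|S|$ for some $n\ge n_0^*$, then $G$ has normal subgroups $H\le\Gamma$ with $H\subseteq S^n$, with $\Gamma/H$ $d$-nilpotent, and with $[G:\Gamma]\le g(d)$.
\end{theorem}

Under the hypothesis $|S^{2n}|\le K|S^n|$ they obtain a similar conclusion with $d=\exp(\exp(O(K^2)))$, and with ineffective bounds on both the threshold and the diameter of $H$ \cite[Theorem 1.23]{tt}.

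\subsection{Outline of new results}

Our first result bounds the number of cosets in Theorem \ref{thm:bgt}. It also gives a logarithmic bound on the class while keeping $H$ inside $A^4$.

\begin{theorem}[effective structure theorem for approximate groups]\label{thm:ag}
Let $K\ge2$, and let $A$ be a $K$-approximate group. Then there are subgroups $H\normal\Gamma\le\la A\ra$ such that
\begin{enumerate}[label=(\roman*)]
\item $A^4$ contains $H$ and a generating set for $\Gamma$;
\item $\Gamma/H$ is nilpotent of class at most $\lceil\log_2K\rceil+1$;
\item $A$ is covered by at most $\exp(K^{6000})$ left cosets of $\Gamma$.
\end{enumerate}
\end{theorem}

We have not tried to optimise the exponent. The theorem makes no claim about the rank of $\Gamma/H$. If $H$ is allowed to lie in $A^{O_K(1)}$, an effective bound on the rank follows from Tointon's nilpotent Freiman theorem \cite{polylog}.

Our main result on balls is as follows; see Theorems \ref{thm:main} and \ref{thm:main.poly} for precise statements.

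\begin{theorem}[sharp effective fine-scale theorem -- simple form]\label{thm:simple}
There is an absolute constant $C_0$, and for each integer $d\ge0$ there is an effectively computable $\eps=\eps(d)>0$, such that the following holds. Suppose that either
\begin{enumerate}[label=(\alph*)]
\item $|S^{2n}|\le(1-\delta)2^{d+1}|S^n|$ for some $\delta\in(0,1)$ and some $n\ge\delta^{-2}\exp(\exp(C_0(d+1)))$; or
\item $|S^n|\le\eps n^{d+1}|S|$ for some $n\in\N$.
\end{enumerate}
Then $G$ has a chain of local Mal'cev--Losert completions, in the sense of \cite{tt}, at scales $r_0<r_1<\cdots<r_s$. Their dimensions are at most $d$ and strictly decreasing, and their complexity is $O_d(1)$. In case (a) we have $n\le r_0\ll_dn$, and in case (b) we have $n^{1/2}\le r_0\le n$.
\end{theorem}

Case (b) is the polynomial-volume theorem of \cite{tt} with the condition $n\ge n_0^*$ removed. In both cases we use the effective part of \cite{tt}, which starts from a ball that is already known to be approximated by a progression. What we supply is an effective proof of that approximation, and the sharp dimension bound in case (a).

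The proof of Theorem \ref{thm:ag} is independent of \cite{tt} and of Theorem \ref{thm:bgt}. It has three steps.
\begin{enumerate}[label=(\arabic*)]
\item A spectral argument produces a set of density $2^{-\ell}$ relative to $A$ whose $\ell^{74}$th power lies in $A^4$, for some $\ell=K^{O(1)}$. The point is that the power is much larger than the number of times the set can double in size.
\item We enlarge this set greedily, doubling its size each time, until it traps every element with many small powers. A convolution argument of Gleason then shows that commutators contract, which gives nilpotence.
\item A discrete Brunn--Minkowski inequality bounds the class. The same inequality gives the dimension bound in Theorem \ref{thm:simple}(a).
\end{enumerate}
These steps occupy Sections \ref{sec:roots}, \ref{sec:zass} and \ref{sec:bm}, each of which begins by identifying the earlier ideas it uses.

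\subsection{First corollaries}

\begin{corollary}[sharp effective finitary Gromov theorem]\label{cor:sharp}
Under either hypothesis of Theorem \ref{thm:simple}, $G$ has normal subgroups $H\le\Gamma$ such that $\Gamma/H$ is $d$-nilpotent and $[G:\Gamma]\le g(d)$. In case (a) we have $H\subseteq S^{O_d(n)}$, and in case (b) we have $H\subseteq S^n$.
\end{corollary}

Thus the quantity $\exp(\exp(O(K^2)))$ in \cite[Theorem 1.23]{tt} can be replaced by $\lfloor\log_2K\rfloor$.

\begin{remark*}
The bounds $d$ and $g(d)$ in case (a) are optimal. Let $F\le\mathrm{GL}_d(\Z)$ have order $g(d)$, let $G=\Z^d\rtimes F$, and let $S=S_0F$ for an $F$-invariant finite symmetric generating set $S_0$ of $\Z^d$. Then $|S^{2n}|/|S^n|\to2^d$. This group has no non-trivial finite normal subgroup, and its nilpotent subgroups of finite index all lie in $\Z^d$ \cite[\S3.6]{tt}. The threshold must also depend on $\delta$, since $S=\{-1,0,1\}^{d+1}\subseteq\Z^{d+1}$ satisfies $|S^{2n}|<2^{d+1}|S^n|$ for every $n$.
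\end{remark*}

Write $\gamma_i(\Gamma)$ for the terms of the lower central series of $\Gamma$.

\begin{corollary}[explicit polynomial-volume theorem]\label{cor:explicit}
There is an absolute constant $C$ such that the following holds for every real $d\ge1$. If $|S^n|\le n^d|S|$ for some $n\ge\exp(\exp(Cd))$, then $G$ has a subgroup $\Gamma$ of index at most $\exp(\exp(Cd))$ with $\gamma_{c+1}(\Gamma)\subseteq S^n$ for some $c\le Cd$. In particular, $G$ is virtually nilpotent if
\[
|S^n|\le n^{(\log\log n)/C}|S|
\]
for some $n\ge\exp(\exp(C))$.
\end{corollary}

This improves the exponent $c(\log\log n)^c$ of Shalom and Tao, and is uniform in $|S|$. The exponent $c\log\log n$ was obtained for residually nilpotent groups in \cite{resid}.

\section{Precise statement of results}\label{sec:statements}

We first recall the objects introduced in \cite[\S2]{tt}, merging their various parameters into a single one.

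\begin{definition*}[Lie progression]
Let $N$ be a simply connected nilpotent Lie group, let $e_1,\ldots,e_d$ be a basis of its Lie algebra, put $u_i=\exp e_i$, and let $L_1,\ldots,L_d\ge1$. The set
\[
\tilde P=\{u_1^{l_1}\cdots u_d^{l_d}:l_i\in\Z,\ |l_i|\le L_i\}
\]
is a \emph{raw Lie progression} of \emph{dimension} $d$ and \emph{complexity} at most $C$ if $d\le C$ and, for all $i<j$ and all choices of signs, we can write
\[
[e_i,e_j]=\sum_{k>j}a_ke_k,\qquad[u_i^{\pm1},u_j^{\pm1}]=u_{j+1}^{b_{j+1}}\cdots u_d^{b_d}.
\]
Here the $a_k$ are rationals with denominator at most $C$, the $b_k$ are integers, and $|a_k|,|b_k|\le CL_k/(L_iL_j)$.

Suppose that $H\normal G'\le G$ with $H$ finite, and that $\pi:\la\tilde P\ra\to G'/H$ is a homomorphism. The preimage $P$ of $\pi(\tilde P)$ in $G'$ is a \emph{Lie progression}, with the same dimension and complexity. Its \emph{injectivity radius} $\inj P$ is the supremum of those $j$ for which $\pi$ is injective on $\tilde P^j$.
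\end{definition*}

Suppose that $G$ has polynomial growth. By a theorem of Losert (see \cite[Theorem 1.4]{tt}), there is a homomorphism $j:G\to F\ltimes N$ whose kernel is the maximal finite normal subgroup of $G$ and whose image is discrete and cocompact. Here $N$ is a simply connected nilpotent Lie group, $F$ is a finite group acting faithfully on $N$, and $j(G)N=F\ltimes N$. The group $F\ltimes N$ is the \emph{Mal'cev--Losert completion} of $G$.

A \emph{Mal'cev--Losert progression} in $G$ is a set $XP$, where $P=j^{-1}(\tilde P)$ for a raw Lie progression $\tilde P$ in $N$ that generates $j(G)\cap N$, and $X\ni1$ is a transversal for $j^{-1}(N)$. Its dimension is $\dim N$, which is the Hirsch length of $G$.

For arbitrary $G$, let $G[r]$ be the group generated by a copy $\hat S$ of $S$ subject to those relations of length at most $r$ that hold in $G$. The projection $G[r]\to G$ maps $\hat S^m$ bijectively onto $S^m$ for $m\le r/2$. Hence each $X\subseteq S^{\lfloor r/2\rfloor}$ has a \emph{lift} $\hat X\subseteq\hat S^{\lfloor r/2\rfloor}$.

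The next definition gives a name to the conclusions of \cite[Theorems 2.4 and 2.10(ii)]{tt}.

\begin{definition*}[Mal'cev--Losert chain]
Let $R,C_1,C_2\in\N$. A \emph{Mal'cev--Losert chain} for $(G,S)$ with \emph{parameters} $(R,C_1,C_2)$ consists of positive integers $\alpha\le C_1$ and $r_0<\cdots<r_s$, and Lie progressions $P_0\subseteq\cdots\subseteq P_s\subseteq G$ of complexity at most $C_1$. Writing $G_i=G[\alpha r_i]$, $d_i=\dim P_i$ and $r_{s+1}=\infty$, we require the following.
\begin{enumerate}[label=(\roman*)]
\item Each $G_i$ has polynomial growth, and $d_0>\cdots>d_s$.
\item We have $G_s=G$, and for $i<s$ we have $G_i=G[q_i]$ for some $q_i\ge r_{i+1}/C_2$.
\item We have $[G:\la P_i\ra]\le g(d_i)$ and $G=S^{g(d_i)}\la P_i\ra$. For every transversal $X_i\subseteq S^{g(d_i)}$ of $\la P_i\ra$ containing $1$, the lift $\hat X_i\hat P_i$ to $G_i$ is defined and is a Mal'cev--Losert progression of dimension $d_i$. Moreover, $G_i\to G$ is injective on $\hat X_i\hat P_i^R$, and
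\[
\hat X_i\hat P_i^m\subseteq\hat S^{mr_i}\subseteq\hat X_i\hat P_i^{C_1m}\qquad(m\in\N).
\]
\item We have $\inj P_s=\infty$, and $C_1^{-1}\inj P_i\le r_{i+1}/r_i\le C_2\inj P_i$ for $i<s$.
\item We have $m^{d_i}\le C_2|S^m|/|S|$ whenever $r_i\le m<r_{i+1}$.
\end{enumerate}
\end{definition*}

\begin{theorem}[sharp effective fine-scale doubling theorem]\label{thm:main}
There is an absolute constant $C_0$ such that the following holds for all integers $d\ge0$ and $R\ge1$ and all $\delta\in(0,1)$. Suppose that
\begin{equation}\label{eq:hyp}
|S^{2n}|\le(1-\delta)2^{d+1}|S^n|\qquad\text{for some }n\ge\delta^{-2}\exp(\exp(C_0(d+1))).
\end{equation}
Then $(G,S)$ has a Mal'cev--Losert chain with parameters $(R,O_d(1),O_{d,R}(1))$ such that $n\le r_0\ll_{d,R}n$ and $\dim P_0\le d$.
\end{theorem}

\begin{theorem}[sharp effective fine-scale polynomial-volume theorem]\label{thm:main.poly}
For all integers $d\ge0$ and $R\ge1$ there is an effectively computable $\eps=\eps(d,R)>0$ such that the following holds. If $|S^n|\le\eps n^{d+1}|S|$ for some $n\in\N$, then $(G,S)$ has a Mal'cev--Losert chain with parameters $(R,O_d(1),O_{d,R}(1))$ such that $n^{1/2}\le r_0\le n<r_1$ and $\dim P_0\le d$.
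\end{theorem}

\section{Background and notation}\label{sec:background}

We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}y^{-1}xy$. Simple commutators are defined by $[x_1]=x_1$ and $[x_1,\ldots,x_i]=[[x_1,\ldots,x_{i-1}],x_i]$. For sets $X$ and $Y$ we write
\[
X^{[Y]}=\{x^y:x\in X,\ y\in Y\},
\]
so that $(X^{[Y]})^{[Y']}=X^{[YY']}$ and $(X^n)^{[Y]}\subseteq(X^{[Y]})^n$. A $K$-approximate group satisfies $|A^j|\le K^{j-1}|A|$.

We use some standard facts without comment. The simple commutators of weight $i$ in a generating set of $\Gamma$ normally generate $\gamma_i(\Gamma)$, and generate it modulo $\gamma_{i+1}(\Gamma)$. For fixed $v\in\Gamma$, the map $x\mapsto[x,v]$ induces a homomorphism $\gamma_i/\gamma_{i+1}\to\gamma_{i+1}/\gamma_{i+2}$. A subgroup of index $k$ in $G$ has a transversal in $S^{k-1}$ and is generated by its intersection with $S^{2k-1}$.

We also use Kneser's theorem \cite[Theorem 5.5]{tv}: if $I$ and $J$ are finite non-empty subsets of an abelian group and $IJ$ has trivial stabiliser, then $|IJ|\ge|I|+|J|-1$.

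The results quoted in the rest of this section are needed only for the applications to balls. None of them depends on Theorem \ref{thm:bgt}, and their constants are effective.

\subsection{Approximate groups}

\begin{prop}\label{prop:quoted.ag}
Let $K\ge1$.
\begin{enumerate}[label=(\alph*)]
\item If $A$ is finite and symmetric and $|A^2|\le K|A|$, then $A$ is covered by at most $4K^4$ left translates of a $2^{12}K^{24}$-approximate group contained in $A^4$.
\item If $|S^{2n}|\le K|S^n|$ and $n\ge2K^2$, then $S^{2n}$ is an $\exp(\exp(O(K^2)))$-approximate group.
\item If $A\subseteq G$ is a $K$-approximate group, $\Gamma\le G$ and $m\ge2$, then $A^m\cap\Gamma$ is a $K^{2m-1}$-approximate group.
\end{enumerate}
\end{prop}

Part (a) is due to Tao \cite{tao.prod}, and appears in this form as \cite[Proposition 3.8]{tt}. Part (b) is \cite[Theorem 1.2]{ttdoubling}. For part (c) see \cite[Lemma 3.10]{tt}.

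\subsection{Lie progressions}

\begin{prop}\label{prop:quoted.lie}
Let $P$ be a Lie progression of complexity at most $C$, and let $\rho\in\N$.
\begin{enumerate}[label=(\alph*)]
\item There is a Lie progression $P'$ of complexity $O_C(1)$ with $\inj P'\ge1$ and $P^\rho\subseteq P'\subseteq P^{O_C(\rho)}$.
\item If $\inj P\ge1$, there are a positive integer $q\ll_{C,\rho}1$ and a Lie progression $P'$ of complexity $O_C(1)$ with $\inj P'\ge\rho$ and $P'\subseteq P^q\subseteq(P')^{O_C(1)}$.
\end{enumerate}
\end{prop}

Part (a) is \cite[Propositions 4.27 and 4.29]{tt}, and part (b) is contained in \cite[Proposition 6.1]{tt}.

\begin{theorem}[Tointon \cite{polylog}; see {\cite[Theorem 4.3 and Proposition 4.4]{tt}}]\label{thm:freiman}
If $A$ is a $K$-approximate group in a nilpotent group of class at most $c$, then there is a Lie progression $P$ of complexity $O_{K,c}(1)$ with $A\subseteq P\subseteq A^{O_{K,c}(1)}$.
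\end{theorem}

\begin{theorem}[Tessera--Tointon {\cite[Theorems 2.4 and 2.10(ii)]{tt}}]\label{thm:tt}
For every $C\in\N$ there is an effectively computable $\rho(C)\in\N$ such that the following holds. Let $R\in\N$ and $n\ge\rho(C)$. Let $P$ be a Lie progression of complexity at most $C$ with $\inj P\ge\rho(C)$ and $\la P\ra\normal G$. Suppose that $X\subseteq S^C$ is a transversal of $\la P\ra$ containing $1$, that $|X|\le C$, and that
\[
XP^m\subseteq S^{mn}\subseteq XP^{Cm}\qquad(m\in\N).
\]
Then $(G,S)$ has a Mal'cev--Losert chain with parameters $(R,O_C(1),O_{C,R}(1))$ such that $n\le r_0\ll_{C,R}n$.
\end{theorem}

\section{Large sets with high powers in an approximate group}\label{sec:roots}

Sanders \cite{sanders.bs} and Croot and Sisask \cite{cs} showed that for every $K$-approximate group $A$ and every $m$ there is a large symmetric set $V$ with $V^m\subseteq A^4$. For $K\ge2$ one can take $|V|\ge\exp(-O(m^2\log^2K))|A|$ \cite[Proposition 4.1]{sanders.br}, and a version allowing conjugation appears in \cite[\S5]{bgt}. In this section we replace $m^2$ by an arbitrarily small power of $m$, at the price of a worse dependence on $K$.

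\begin{prop}\label{prop:roots}
Let $K\ge2$ and $k,t\in\N$, and let $A$ be a $K$-approximate group. Then there is a symmetric set $V\subseteq A^2$ such that
\[
\bigl(V^{[A^8]}\bigr)^{t^k}\subseteq A^4,
\]
and such that $A$ is covered by at most $2^\Lambda$ left translates of $V$, where $\Lambda=2^{20}kK^{2k+23}t^5$.
\end{prop}

The proof is a quantitative version of the compact-operator argument behind the Peter--Weyl theorem. As in Bogolyubov's method, repeated convolution suppresses the small eigenvalues.

\begin{proof}
Let $G=\la A\ra$ act on the real Hilbert space $\ell^2(G)$ by left translation. The operator
\[
T\phi(x)=\frac1{|A|}\sum_{a\in A}\phi(xa)
\]
is a self-adjoint contraction commuting with this action. Put $v=|A|^{-1/2}1_A$ and $f=T^kv$, so that $\|f\|_2\le1$. The function $\lambda(g)=\|gf-f\|_2$ is subadditive and satisfies $\lambda(g^{-1})=\lambda(g)$.

We first claim that
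\begin{equation}\label{eq:coercive}
\lambda(g)\le(2K)^{-k}\quad\Longrightarrow\quad g\in A^4.
\end{equation}
The function $Tv$ is supported on $A^2$ and has sum $|A|^{1/2}$, so $\|Tv\|_2\ge K^{-1/2}$ by Cauchy--Schwarz. If $g\notin A^4$ then $gTv$ and $Tv$ have disjoint supports. Hence $w=gv-v$ satisfies $\|Tw\|_2\ge K^{-1/2}$ and $\|w\|_2\le2$. Jensen's inequality, applied to the spectral measure of $T$ at $w/\|w\|_2$, gives
\[
\lambda(g)=\|T^kw\|_2\ge\|Tw\|_2^k\,\|w\|_2^{1-k}>(2K)^{-k}.
\]
This proves \eqref{eq:coercive}. It follows that the symmetric set
\[
V=\{g\in A^2:\lambda(g^y)\le(2Kt)^{-k}\text{ for all }y\in A^8\}
\]
satisfies the required inclusion.

It remains to cover $A$. Let $\Omega=A^{k+10}$, and let $T_\Omega$ be the compression of $T$ to $\ell^2(\Omega)$. For $z\in A^9$, the functions $T^jzv$ with $0\le j\le k$ are all supported in $\Omega$, so $zf=T_\Omega^kzv$. The squared Hilbert--Schmidt norm of $T_\Omega$ is at most $|\Omega|/|A|\le K^{k+9}$.

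Set $\theta=1/(12Kt)$ and $\beta=\theta^k$. Let $E$ be the span of the eigenvectors of $T_\Omega$ whose eigenvalues exceed $\theta$ in absolute value, and let $\Pi$ be the orthogonal projection of $\ell^2(G)$ onto $E$. Then
\[
D:=\dim E\le144K^{k+11}t^2,\qquad\|zf-\Pi zf\|_2\le\beta\quad(z\in A^9).
\]
For $a\in A$ and $y\in A^8$ we therefore have
\begin{equation}\label{eq:compress}
\|ayf-\Pi a\Pi yf\|_2\le\|ayf-\Pi ayf\|_2+\|\Pi a(yf-\Pi yf)\|_2\le2\beta.
\end{equation}

The operators $\Pi a\Pi$ lie in the unit ball of the $D^2$-dimensional space of operators on $E$, with the operator norm. By the usual volume argument, this ball is covered by at most $(3/\beta)^{D^2}$ balls of radius $\beta$. If $\Pi a\Pi$ and $\Pi a'\Pi$ lie in the same such ball, then \eqref{eq:compress} gives
\[
\lambda\bigl((a^{-1}a')^y\bigr)=\|a'yf-ayf\|_2\le6\beta\le(2Kt)^{-k}\qquad(y\in A^8),
\]
and so $a'\in aV$. Thus $A$ is covered by at most $(3/\beta)^{D^2}$ left translates of $V$. Finally,
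\[
D^2\log_2(3/\beta)\le144^2K^{2k+22}t^4\cdot36kKt\le\Lambda.\qedhere
\]
\end{proof}

\section{A finitary Zassenhaus-type theorem}\label{sec:zass}

Zassenhaus's lemma says that the elements of a discrete subgroup of a Lie group that lie close enough to the identity generate a nilpotent group. In this section we prove a combinatorial analogue. Throughout the section, $\ell\ge2^{10}$ is a power of $2$.

\begin{prop}\label{prop:zass}
Suppose that $B_0$ and $Y$ are finite symmetric subsets of a group $G$ such that
\[
\bigl(B_0^{[Y^{4\ell}]}\bigr)^{\ell^{72}}\subseteq Y\qquad\text{and}\qquad|Y|<2^{\ell-1}|B_0|.
\]
Then there are a symmetric set $B\supseteq B_0$ with $B^{\ell^{50}}\subseteq Y$, and a subgroup $H\subseteq B^2$ normalised by $Y$, such that
\begin{enumerate}[label=(\roman*)]
\item every subgroup contained in $B^{\ell^{50}}$ is contained in $H$;
\item $[x,y]\in B^2$ for all $x,y\in B^2$;
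\item $\la B\ra/H$ is nilpotent.
\end{enumerate}
\end{prop}

The method of estimating second differences of a convolution is Gleason's \cite{gleason}; see \cite{tao.book} for an exposition. Lemmas \ref{lem:product} and \ref{lem:comm} are versions of the Gleason lemmas of Breuillard, Green and Tao \cite{bgt}. Such lemmas need a trapping condition, which in \cite{bgt} comes from a Lie model. We obtain it instead from an extremal argument, in Lemma \ref{lem:trap}.

\subsection{Products of elements with small powers}

We work in the group algebra $\R[G]$, identifying group elements with point masses and writing convolution as multiplication. In this section $\|\cdot\|$ is the $\ell^1$ norm. If $\phi$ is a finitely supported probability measure, then $x\mapsto\|(x-1)\phi\|$ is subadditive, and
\begin{equation}\label{eq:support}
\|(x-1)\phi\|<2\quad\Longrightarrow\quad x\in(\supp\phi)(\supp\phi)^{-1}.
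\end{equation}
Since $(x-1)y=y(x^y-1)$, we also have
\begin{equation}\label{eq:conv}
\|(x-1)\nu\eta\|\le\|\nu\|\max_{y\in Y}\|(x^y-1)\eta\|
\end{equation}
whenever $\nu,\eta\in\R[G]$ and $\nu$ is supported in the finite set $Y$.

\begin{lemma}\label{lem:folner}
Let $Q$ and $F$ be finite symmetric sets and let $p\in\N$. If $|Q^pF|\le2^\ell|F|$, then there is a probability measure $\psi$ supported in $Q^{p-1}F$ such that $\|(q-1)\psi\|\le2\ell/p$ for all $q\in Q$.
\end{lemma}

\begin{proof}
For some $0\le j<p$, the set $X=Q^jF$ satisfies $|QX|\le2^{\ell/p}|X|$. Let $\psi$ be uniform on $X$. Then
\[
\|(q-1)\psi\|=\frac{2|qX\setminus X|}{|X|}\le2\min\{1,2^{\ell/p}-1\}\le\frac{2\ell}p.\qedhere
\]
\end{proof}

The next lemma shows that if the elements of $Q$ individually have many small powers, then the powers of the set $Q$ grow sublinearly.

\begin{lemma}\label{lem:sublinear}
Let $n\in\N$, and let $u\ge1$ be a power of $2$. Suppose that $Q$, $D$ and $Y$ are finite symmetric sets such that $|Y|\le2^\ell|D|$, $D^{u\ell^3}\subseteq Y$ and $Q^n\subseteq D$. Suppose also that
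\[
(q^j)^y\in D\qquad\text{for all }q\in Q,\ y\in Y\text{ and }0\le j\le2u^4n.
\]
Then $Q^{u^4n}\subseteq D^{u\ell^3}$.
\end{lemma}

\begin{proof}
Put $a_i=(2^i-\frac12)\ell^3$. We show by induction that $Q^{16^in}\subseteq D^{a_i}$ whenever $2^i\le u$. The case $i=0$ holds by hypothesis. Suppose that $2^{i+1}\le u$, and that $Q^p\subseteq D^{a_i}$ with $p=16^in$.

Both $Q^pD$ and $D^{\ell^3/8+1}$ lie in $Y$. Lemma \ref{lem:folner} therefore gives probability measures $\psi$ on $Q^{p-1}D$ and $\eta$ on $D^{\ell^3/8}$ such that
\[
\|(q-1)\psi\|\le\frac{2\ell}p\quad(q\in Q),\qquad\|(x-1)\eta\|\le\frac{16}{\ell^2}\quad(x\in D).
\]
Set $\phi=\psi\eta$ and $M=32p\le2u^4n$, and let $q\in Q$. Since $(q-1)\psi$ is supported in $Y$, it follows from \eqref{eq:conv} that
\[
\|(q^j-1)(q-1)\phi\|\le\frac{32}{p\ell}\qquad(0\le j<M).
\]
The identity
\[
M(q-1)=(q^M-1)-\sum_{j=0}^{M-1}(q^j-1)(q-1)
\]
now gives
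\[
\|(q-1)\phi\|\le\frac2M+\frac{32}{p\ell}<\frac1{8p}.
\]
Thus $\|(x-1)\phi\|<2$ for all $x\in Q^{16p}$. By \eqref{eq:support},
\[
Q^{16p}\subseteq Q^pD^{\ell^3/4+2}Q^p\subseteq D^{2a_i+\ell^3/2}=D^{a_{i+1}}.\qedhere
\]
\end{proof}

\subsection{Construction of a trapping set}

For the rest of the section, let $B_0$ and $Y$ be as in Proposition \ref{prop:zass}, and abbreviate $X^{(s)}=X^{[Y^s]}$.

\begin{lemma}[trapping]\label{lem:trap}
There is a symmetric set $B\supseteq B_0$ such that $Z=B^{(2)}$ satisfies $Z^{\ell^{71}}\subseteq Y$, and such that for every $g\in G$,
\begin{equation}\label{eq:trap}
g^i\in Z^{\ell^{50}}\text{ for all }0\le i\le2\ell^{72}\quad\Longrightarrow\quad g\in B^2.
\end{equation}
\end{lemma}

\begin{proof}
For $0\le j\le\ell-1$, call a symmetric set $B\supseteq B_0$ \emph{$j$-admissible} if
\[
|B|\ge2^j|B_0|\qquad\text{and}\qquad\bigl(B^{(4(\ell-j))}\bigr)^{(\ell-j)\ell^{71}}\subseteq Y.
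\]
The set $B_0$ is $0$-admissible. Let $j$ be maximal such that there is a $j$-admissible set, and let $B$ be such a set. Certainly $Z^{\ell^{71}}\subseteq Y$. Since $B\subseteq Y$ and $|Y|<2^{\ell-1}|B_0|$, we have $j\le\ell-2$. Put $s=4(\ell-j-1)$ and $p=(\ell-j-1)\ell^{71}$, so that
\begin{equation}\label{eq:adm}
\bigl(B^{(s+4)}\bigr)^{p+\ell^{71}}\subseteq Y.
\end{equation}

Suppose that $g$ satisfies the hypothesis of \eqref{eq:trap}, and set
\[
Q=\{1,g,g^{-1}\}^{(s+1)},\qquad D=\bigl(B^{(s+4)}\bigr)^{\ell^{50}}.
\]
For $q\in Q$, $y\in Y$ and $0\le i\le2\ell^{72}$, we have $(q^i)^y\in(Z^{\ell^{50}})^{(s+2)}\subseteq D$. In particular $Q\subseteq D$. Moreover $B_0\subseteq D$, and $D^{\ell^{21}}\subseteq Y$ by \eqref{eq:adm}. Lemma \ref{lem:sublinear}, with $n=1$ and $u=\ell^{18}$, therefore gives
\begin{equation}\label{eq:Qp}
Q^p\subseteq Q^{\ell^{72}}\subseteq\bigl(B^{(s+4)}\bigr)^{\ell^{71}}.
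\end{equation}

Consider the symmetric set $B'=B\cup gB\cup Bg^{-1}$. A product of $p$ elements of $(B')^{(s)}$ has the form $w_0x_1w_1\cdots x_aw_a$. Here $a\le p$, each $x_i$ lies in $\{g,g^{-1}\}^{(s)}$, and the $w_i$ are possibly empty words in $B^{(s)}$ of total length $p$. This product equals
\[
(w_0w_1\cdots w_a)\,x_1^{w_1\cdots w_a}\,x_2^{w_2\cdots w_a}\cdots x_a^{w_a}.
\]
Each $w_i\cdots w_a$ lies in $Y$ by \eqref{eq:adm}, so each of the displayed conjugates lies in $Q$. By \eqref{eq:Qp} and \eqref{eq:adm}, we conclude that
\[
\bigl((B')^{(s)}\bigr)^p\subseteq\bigl(B^{(s)}\bigr)^pQ^p\subseteq Y.
\]
As $B'$ is not $(j+1)$-admissible, we must have $|B'|<2^{j+1}|B_0|\le2|B|$. Hence $gB$ meets $B$, and so $g\in B^2$.
\end{proof}

\subsection{Product and commutator estimates}

Fix $B$ and $Z$ as in Lemma \ref{lem:trap}. For $n\in\N$, define the symmetric set
\[
E_n=\{g\in G:g^i\in B^2\text{ for all }0\le i\le n\},
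\]
so that $B^2=E_1\supseteq E_2\supseteq\cdots$.

\begin{lemma}\label{lem:product}
For every $n\in\N$ we have $\bigl(E_n^{[Y]}\bigr)^n\subseteq Z^{\ell^{22}}$.
\end{lemma}

\begin{proof}
Put $Q=E_n^{[Y]}$ and $D=Z^2$. Then $(q^i)^y\in D$ for all $q\in Q$, $y\in Y$ and $0\le i\le n$. In particular $Q\subseteq D$, so there is a largest $p\in\{1,\ldots,n\}$ with $Q^p\subseteq D$. By Lemma \ref{lem:sublinear},
\begin{equation}\label{eq:u}
Q^{u^4p}\subseteq Z^{2u\ell^3}
\end{equation}
for every power of two $u\le2\ell^{18}$ with $2u^4p\le n$.

Suppose that $32\ell^{72}p\le n$. Taking $u=2\ell^{18}$ gives $Q^{16\ell^{72}p}\subseteq Z^{\ell^{50}}$. Then \eqref{eq:trap} gives $Q^{8p}\subseteq B^2\subseteq D$, contradicting the maximality of $p$. Thus $n<32\ell^{72}p$.

If $n<2p$ then $Q^n\subseteq Z^4$ and we are done. Otherwise, let $u$ be the largest power of $2$ with $2u^4p\le n$. Then $u\le\ell^{18}$ and $n<32u^4p$, so \eqref{eq:u} gives $Q^n\subseteq Z^{64\ell^{21}}\subseteq Z^{\ell^{22}}$.
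\end{proof}

\begin{lemma}\label{lem:comm}
If $g\in E_n$ and $b\in B^2$ then $[g,b]\in E_{2n}$.
\end{lemma}

\begin{proof}
Put $Q=E_n^{[Y]}$. By Lemma \ref{lem:product}, $Q^{\ell^{27}n}B\subseteq Z^{\ell^{49}+1}\subseteq Y$. Applying Lemma \ref{lem:folner} twice with $F=B$, we obtain probability measures $\psi$ on $Z^{\ell^{49}+1}$ and $\eta$ on $Z^{\ell^{49}}$ such that
\[
\|(q-1)\psi\|\le\frac2{\ell^{26}n}\quad(q\in Q),\qquad\|(z-1)\eta\|\le\frac2{\ell^{48}}\quad(z\in Z).
\]
The measure $\sigma=\psi\eta$ is supported in $Z^{3\ell^{49}}$. For every $y\in Y$ it satisfies
\begin{equation}\label{eq:sigma}
\|(g^y-1)\sigma\|\le\frac2{\ell^{26}n},\qquad\|(b^y-1)\sigma\|\le\frac4{\ell^{48}}.
\end{equation}
The first bound holds because $g^y\in Q$. The second follows from \eqref{eq:conv}, because $b^{yy'}\in Z^2$ for all $y'\in Y$.

Let $\phi=\sigma\sigma$. Both $(g-1)\sigma$ and $(b-1)\sigma$ are supported in $Y$. By \eqref{eq:conv} and \eqref{eq:sigma}, each of $(g-1)(b-1)\phi$ and $(b-1)(g-1)\phi$ therefore has norm at most $8/(\ell^{74}n)$. Since
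\[
[g,b]-1=g^{-1}b^{-1}\bigl((g-1)(b-1)-(b-1)(g-1)\bigr),
\]
it follows that $\|([g,b]-1)\phi\|\le16/(\ell^{74}n)$.

For $0\le i\le4\ell^{72}n$ we deduce that $\|([g,b]^i-1)\phi\|\le64/\ell^2<2$. By \eqref{eq:support}, this gives $[g,b]^i\in Z^{12\ell^{49}}\subseteq Z^{\ell^{50}}$. Applying \eqref{eq:trap} to $[g,b]^j$ for each $0\le j\le2n$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:zass}]
Set $H=\bigcap_nE_n\subseteq B^2$. By \eqref{eq:trap}, every subgroup contained in $Z^{\ell^{50}}$ is contained in $B^2$, and hence in $H$. This gives (i).

Lemma \ref{lem:product} shows that $(H^{[Y]})^n\subseteq Z^{\ell^{22}}$ for every $n$. The group $\la H^{[Y]}\ra$ therefore lies in $Z^{\ell^{22}}$, and hence in $H$. Thus $H$ is a subgroup normalised by $Y$, and in particular by $B$.

Conclusion (ii) is the case $n=1$ of Lemma \ref{lem:comm}. The same lemma shows by induction that every simple commutator of weight $j+1$ in elements of $B$ lies in $E_{2^j}$. The sets $E_n$ are finite and decreasing, so $E_{2^j}=H$ for some $j$. This gives (iii).
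\end{proof}

\section{A discrete Brunn--Minkowski inequality}\label{sec:bm}

In this section we show that each abelian section of a group in which a set is long, and meets no small subgroups, contributes a factor of almost $2$ to its doubling. For subsets of $\Z^h$, estimates of this kind are due to Green and Tao \cite{gt}; see also \cite{mrsz}. For nilpotent Lie groups see \cite{pozuelo}. We adapt the classical level-set proof of the Pr\'ekopa--Leindler inequality.

\begin{prop}\label{prop:bm}
Let $A$ be a finite symmetric subset of a group $G$, let $\eps>0$, and let
\[
G\ge\Gamma_1\ge\Delta_1\ge\Gamma_2\ge\Delta_2\ge\cdots\ge\Gamma_h\ge\Delta_h
\]
be subgroups such that each $\Delta_i$ is normal in $\Gamma_i$ with abelian quotient. Suppose that for each $i$,
\begin{enumerate}[label=(\alph*)]
\item the image of $A^4\cap\Gamma_i$ in $\Gamma_i/\Delta_i$ contains no non-trivial subgroup;
\item there is a finite non-empty set $F_i\subseteq\Gamma_i$, whose elements are distinct modulo $\Delta_i$, with $|AF_i|\le\eps^2|F_i||A|$.
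\end{enumerate}
Then $|A^2|\ge(1-2h\eps)2^h|A|$.
\end{prop}

\begin{proof}
We may assume that $2h\eps<1$. We first find $X\subseteq A$ with $|X|\ge(1-h\eps)|A|$ such that
\begin{equation}\label{eq:spread}
|X\cap x\Delta_i|\le\eps|X\cap x\Gamma_i|\qquad\text{for all }x\in G\text{ and all }i.
\end{equation}
Start with $X=A$. As long as some pair $(x,i)$ violates \eqref{eq:spread}, delete all of $X\cap x\Gamma_i$. This removes at most $\eps^{-1}|A\cap x\Delta_i|$ elements. For fixed $i$, the cosets $x\Gamma_i$ that are used are distinct. The sets $(A\cap x\Delta_i)z\subseteq xz\Delta_i$, for these $x$ and for $z\in F_i$, are therefore disjoint subsets of $AF_i$. Hence the deletions with index $i$ remove at most $\eps^{-1}|AF_i|/|F_i|\le\eps|A|$ elements in total, as required.

For a subgroup $L\le G$, let $\kappa(L)\ge1$ be the minimum of
\[
\frac{|UW^{-1}|}{\sqrt{|U||W|}}
\]
over all non-empty sets of the form $U=X\cap xL$ and $W=X\cap yL$. Given such $U,W$ and a subgroup $L'\le L$, write $U_a=X\cap xa$ and $W_b=X\cap yb$ for cosets $a,b\in L/L'$. Let $u=\max_a|U_a|$ and $w=\max_b|W_b|$.

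We claim first that $\kappa(L)\ge\kappa(L')$. Fix $b$ with $|W_b|=w$. The sets $U_aW_b^{-1}$ are disjoint as $a$ varies, so
\[
|UW^{-1}|\ge\kappa(L')\sum_a\sqrt{|U_a|w}\ge\kappa(L')\sqrt{w/u}\,|U|.
\]
By symmetry, $|UW^{-1}|\ge\kappa(L')\sqrt{u/w}\,|W|$. The claim follows on taking the geometric mean.

We claim next that $\kappa(\Gamma_i)\ge(2-\eps)\kappa(\Delta_i)$. Take $L=\Gamma_i$ and $L'=\Delta_i$. For $0\le\tau<1$, consider the non-empty subsets
\[
I_\tau=\{a:|U_a|>\tau u\},\qquad J_\tau=\{b:|W_b|>\tau w\}
\]
of the abelian group $\Gamma_i/\Delta_i$. The stabiliser of $I_\tau J_\tau^{-1}$ lies in $I_\tau^{-1}I_\tau J_\tau^{-1}J_\tau$, and hence in the image of $A^4\cap\Gamma_i$. It is therefore trivial, and Kneser's theorem gives $|I_\tau J_\tau^{-1}|\ge|I_\tau|+|J_\tau|-1$.

Since $U_aW_b^{-1}\subseteq xab^{-1}y^{-1}$, each coset $e\in I_\tau J_\tau^{-1}$ satisfies
\[
|UW^{-1}\cap xey^{-1}|\ge\tau\kappa(\Delta_i)\sqrt{uw}.
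\]
Summing over $e$, we obtain
\begin{align*}
\frac{|UW^{-1}|}{\kappa(\Delta_i)}&\ge\sqrt{uw}\int_0^1|I_\tau J_\tau^{-1}|\,d\tau\\
&\ge\sqrt{uw}\Bigl(\frac{|U|}u+\frac{|W|}w-1\Bigr)\ge2\sqrt{|U||W|}-\sqrt{uw}.
\end{align*}
By \eqref{eq:spread} we have $u\le\eps|U|$ and $w\le\eps|W|$, which proves the second claim.

The two claims give $\kappa(G)\ge(2-\eps)^h$. Hence
\[
|A^2|\ge|XX^{-1}|\ge(2-\eps)^h(1-h\eps)|A|\ge(1-2h\eps)2^h|A|.\qedhere
\]
\end{proof}

\section{Proof of the main results}

\subsection{Approximate groups}

\begin{proof}[Proof of Theorem \ref{thm:ag}]
Let $t$ be the least power of $2$ with $t\ge K^{941}$, and put $\ell=t^6\le K^{5652}$. Apply Proposition \ref{prop:roots} with $k=444$. Then $t^k=\ell^{74}$ and $\Lambda\le2^{29}K^{911}t^5\le\ell/2$. We obtain a symmetric set $V\subseteq A^2$ such that $(V^{[A^8]})^{\ell^{74}}\subseteq A^4$, and such that $A$ is covered by at most $2^{\ell/2}$ left translates of $V$. Set
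\[
B_0=V^{[A^4]},\qquad Y=\bigl(V^{[A^8]}\bigr)^{\ell^{72}}.
\]
Then $Y^{4\ell}\subseteq A^4$, so $B_0^{[Y^{4\ell}]}\subseteq V^{[A^8]}$. Moreover,
\[
|Y|\le K^3|A|\le K^32^{\ell/2}|V|<2^{\ell-1}|B_0|.
\]
Proposition \ref{prop:zass} therefore applies. Let $B$ and $H$ be as given there, and set $\Gamma=\la V\ra H\le\la B\ra$. Conclusions (i) and (iii) of the theorem hold, and $\Gamma/H$ is nilpotent, of class $c$ say.

Put $h=\lceil\log_2K\rceil+1$, and suppose for a contradiction that $c>h$. Write $\Gamma_i=\gamma_i(\Gamma)H$, and choose $v_1,\ldots,v_c\in V$ with $z=[v_1,\ldots,v_c]\notin H$. For $1\le i\le h$, let $\Delta_i\ge\Gamma_{i+1}$ be the kernel of the homomorphism
\[
\pi_i:\Gamma_i\to\Gamma_c/H,\qquad x\mapsto[x,v_{i+1},\ldots,v_c]H.
\]
We check the hypotheses of Proposition \ref{prop:bm}.

If $x\in A^4\cap\Gamma_i$ then $[x,v_{i+1}]=(v_{i+1}^{-1})^xv_{i+1}\in B_0^2$. By Proposition \ref{prop:zass}(ii), it follows that $\pi_i(x)\in B^2H/H$. Every subgroup contained in $B^2H\subseteq B^4$ lies in $H$, so hypothesis (a) holds.

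The elements $x_i=[v_1,\ldots,v_i]$ and $z$ lie in $B^2$, and $\pi_i(x_i)=zH$. The order of $zH$ exceeds $\ell$, since otherwise the subgroup $\la z\ra H$ would lie in $B^{2\ell+2}$ and hence in $H$. Thus $F_i=\{x_i^j:0\le j<\ell\}$ consists of $\ell$ elements that are distinct modulo $\Delta_i$. As $F_i\subseteq Y\subseteq A^4$, we have $|AF_i|\le K^4|A|$. Hypothesis (b) therefore holds with $\eps=K^2\ell^{-1/2}$.

Since $2h\eps<\frac12$, Proposition \ref{prop:bm} gives $|A^2|>2^{h-1}|A|\ge K|A|$, a contradiction.
\end{proof}

\subsection{Balls with small doubling}

The deduction of the next statement from Theorem \ref{thm:ag} follows \cite[\S11]{bgt}.

\begin{prop}\label{prop:gromov}
There is an absolute constant $C$ such that the following holds for every $K\ge2$. If $|S^{2n}|\le K|S^n|$ for some $n\ge\exp(K^C)$, then $G$ has a subgroup $\Gamma$ of index at most $\exp(K^C)$ with $\gamma_{c+1}(\Gamma)\subseteq S^{16n}$ for some $c\le C\log K$. In particular, $G$ is virtually nilpotent.
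\end{prop}

\begin{proof}
Apply Theorem \ref{thm:ag} to the approximate group in $S^{4n}$ given by Proposition \ref{prop:quoted.ag}(a). For a suitable $C$, this gives a subgroup $\Gamma$ and $c\le C\log K$ such that $\gamma_{c+1}(\Gamma)\subseteq S^{16n}$, and such that $S^n$ meets at most $\exp(K^C)\le n$ left cosets of $\Gamma$.

Two consecutive terms of the sequence $\Gamma\subseteq S\Gamma\subseteq\cdots\subseteq S^n\Gamma$ must then be equal. Hence $G=S^n\Gamma$, which gives the bound on the index. The centraliser in $\Gamma$ of the finite normal subgroup $\gamma_{c+1}(\Gamma)$ is nilpotent and has finite index.
\end{proof}

\begin{prop}\label{prop:hirsch}
If $C_0$ is large enough and $(G,S)$ satisfies \eqref{eq:hyp}, then $G$ is virtually nilpotent of Hirsch length at most $d$.
\end{prop}

\begin{proof}
Put $h=d+1$ and $K=2^h$. Let $\Gamma$ and $c$ be as in Proposition \ref{prop:gromov}, and let $k=[G:\Gamma]$. The group $\Gamma$ is generated by $\Gamma\cap S^{2k-1}$. The simple commutators of weight at most $c$ in these generators lie in $S^t$, where $t=2^{c+2}k\le\exp(K^{O(1)})$.

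Adjoining these commutators one at a time, we refine the lower central series between $\gamma_{c+1}(\Gamma)$ and $\Gamma$ to a series with cyclic factors, each generated by the image of an element of $S^t$. Since $\gamma_{c+1}(\Gamma)$ is finite, the number of infinite factors is the Hirsch length of $G$.

Suppose that there are at least $h$ infinite factors. Choose $h$ of them, say $\Gamma_i/\Delta_i$ in descending order, with generators $x_i\in S^t$. Put $A=S^n$ and $F_i=\{x_i^j:0\le j\le n/t\}\subseteq A$. Hypothesis (a) of Proposition \ref{prop:bm} holds because $\Z$ has no non-trivial finite subgroup. Hypothesis (b) holds with $\eps=(Kt/n)^{1/2}$, because $|AF_i|\le K|A|$ and $|F_i|\ge n/t$.

If $C_0$ is large enough then $n>4h^2Kt/\delta^2$, so that $2h\eps<\delta$. Proposition \ref{prop:bm} then gives $|S^{2n}|>(1-\delta)2^{d+1}|S^n|$, contradicting \eqref{eq:hyp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
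We first verify the hypotheses of Theorem \ref{thm:tt}, arguing as in \cite[Proposition 4.36 and Theorem 6.5]{tt}. Apply Proposition \ref{prop:gromov} with $K=2^{d+1}$ and pass to the normal core. This gives $\Gamma\normal G$ of index $k\ll_d1$, and $c\ll_d1$, such that $H=\gamma_{c+1}(\Gamma)\subseteq S^{16n}$.

Let $X\subseteq S^k$ be a transversal of $\Gamma$ containing $1$. Put $n_1=16kn$ and $A=S^{3n_1}\cap\Gamma\supseteq H$. By Proposition \ref{prop:quoted.ag}(b) and (c), $A$ is an $O_d(1)$-approximate group. Applying Theorem \ref{thm:freiman} in $\Gamma/H$ and pulling back, we obtain a Lie progression $P\subseteq\Gamma$ of complexity $O_d(1)$, and a positive integer $a\ll_d1$, such that
\[
A\subseteq P\subseteq S^{an_1}.
\]
We have $S^{n_1}X\subseteq S^{2n_1}\subseteq XA\subseteq XP$. By induction, $S^{mn_1}\subseteq XP^m$ for all $m\in\N$. In particular $\la P\ra=\Gamma$.

Let $\rho\in\N$. Proposition \ref{prop:quoted.lie} gives Lie progressions $P'$ and $P''$ of complexity $O_d(1)$, and positive integers $b\ll_d1$ and $q\ll_{d,\rho}1$, such that $\inj P''\ge\rho$ and
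\[
P^\rho\subseteq P'\subseteq P^{b\rho},\qquad P''\subseteq(P')^q\subseteq(P'')^{O_d(1)}.
\]
Writing $q'=b\rho q$, we have $P''\subseteq P^{q'}\subseteq(P'')^{O_d(1)}$, and so $\la P''\ra=\Gamma$. Put $n_2=(a+1)q'n_1\ge\rho$. Then
\[
X(P'')^m\subseteq S^{mn_2}\subseteq XP^{(a+1)q'm}\subseteq X(P'')^{O_d(m)}\qquad(m\in\N).
\]
The last implied constant, the complexity of $P''$, and $k$ are all bounded by some $C\ll_d1$ that does not depend on $\rho$. We may therefore take $\rho=\rho(C)$ and apply Theorem \ref{thm:tt} at scale $n_2$. This gives a chain with the required parameters and with $16n\le n_2\le r_0\ll_{d,R}n$.

It remains to bound the dimension. Since $\alpha r_0\ge4n$, the balls of radius $n$ and $2n$ in $G_0=G[\alpha r_0]$ have the same sizes as those in $G$. Thus $(G_0,\hat S)$ also satisfies \eqref{eq:hyp}. Its Hirsch length is $\dim P_0$ by property (iii) of the chain, so Proposition \ref{prop:hirsch} gives $\dim P_0\le d$.
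\end{proof}

\subsection{Balls of polynomial size}

We use the following standard pigeonhole argument.

\begin{lemma}\label{lem:pigeon}
Let $d>0$ and $n\ge2^{40}$. If $|S^n|\le n^d|S|$, then $|S^{2m}|\le2^{5d}|S^m|$ for some integer $m\in[n^{1/2},n^{3/4}]$.
\end{lemma}

\begin{proof}
Let $J=\lfloor\frac14\log_2n\rfloor-1\ge\frac15\log_2n$, and put $m_j=2^j\lceil n^{1/2}\rceil\le n^{3/4}$ for $0\le j\le J$. The product of the $J$ ratios $|S^{m_{j+1}}|/|S^{m_j}|$ is at most $n^d$. One of them is therefore at most $n^{d/J}\le2^{5d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main.poly}]
Since $|S^n|\ge|S|$, the hypothesis forces $n^{d+1}\ge1/\eps$. By taking $\eps\le1$ small, we may thus assume that $n$ exceeds any given effective function of $d$ and $R$.

Lemma \ref{lem:pigeon} gives $m\in[n^{1/2},n^{3/4}]$ with $|S^{2m}|\le2^{5(d+1)}|S^m|$. Apply Theorem \ref{thm:main} at scale $m$, with $5(d+1)$ in place of $d$ and with $\delta=\frac12$. This gives a chain with parameters $(R,O_d(1),O_{d,R}(1))$ and with $n^{1/2}\le r_0\ll_{d,R}n^{3/4}$. For large $n$ we therefore have $r_0\le n$.

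Let $i$ be such that $r_i\le n<r_{i+1}$. Property (v) of the chain gives
\[
n^{\dim P_i}\ll_{d,R}|S^n|/|S|\le\eps n^{d+1},
\]
with an implied constant independent of $\eps$. If $\eps$ is small enough, it follows that $\dim P_i\le d$. Discarding the terms with index less than $i$ gives the required chain.
\end{proof}

Theorem \ref{thm:simple} is the case $R=1$ of Theorems \ref{thm:main} and \ref{thm:main.poly}.

\section{Applications}

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
Take the chain given by Theorem \ref{thm:main} or \ref{thm:main.poly} with $R=1$, and let $j:G_0\to F\ltimes N$ be the map from $G_0$ to its Mal'cev--Losert completion. By property (iii), $\ker j\subseteq\hat P_0\subseteq\hat S^{r_0}$, and $j^{-1}(N)$ has index at most $g(\dim P_0)\le g(d)$ in $G_0$.

The quotient $j^{-1}(N)/\ker j$ is generated by a raw Lie progression of dimension at most $d$, so it is $d$-nilpotent. We may therefore take $H$ and $\Gamma$ to be the images in $G$ of the normal subgroups $\ker j$ and $j^{-1}(N)$.
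\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:explicit}]
Let $m$ be as in Lemma \ref{lem:pigeon}. If $C$ is large enough, then $16m\le n$, and $m\ge n^{1/2}$ exceeds the threshold of Proposition \ref{prop:gromov} for $K=2^{5d}$. That proposition gives the first assertion, and shows that $G$ is virtually nilpotent. The second assertion follows on taking $d=(\log\log n)/C$.
\end{proof}

\end{document}
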